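\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\title{Surface bundles over surfaces are flat after one stabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every surface bundle over a surface, with fibre of genus at least two, becomes flat after fibre sum with one trivial bundle over the torus. More generally, such a bundle is flat as soon as its monodromy is trivial along a non-separating simple closed curve. For a section, Milnor's inequality is the only obstruction to being a closed leaf once the bundle has been stabilised. We also prove that every flat circle bundle over a surface of genus at least two bounds a flat disc bundle, with no stabilisation at all.
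\end{abstract}

\maketitle

\section{Introduction}

A surface bundle is flat if it carries a smooth foliation complementary to the fibres. For fibres of genus $h\geq 2$ this means that its monodromy lifts from the mapping class group $\Gamma_h$ to $\Diff^+(\Sigma_h)$. Morita \cite{Mor1} found bundles over bases of higher dimension that are not flat. Whether there is such a bundle over a surface is a basic question of the subject (cf.\ \cite{KM}, \cite{BCS}, \cite{MT}).

Kotschick and Morita \cite{KM} proved that every surface bundle over a surface becomes flat after sufficiently many \emph{stabilisations}, that is, fibre sums with $\Sigma_h\times T^2$. They lift the monodromies of the standard generators arbitrarily. The surface relation then fails by an element $W\in\Diff_0(\Sigma_h)$, which is a product of commutators by Thurston's theorem, and each commutator costs one handle. This gives no control on the number of handles. Moreover, Bowden, Hensel and Webb \cite{BHW} have since shown that commutator length is unbounded on $\Diff_0(\Sigma_h)$. Our main result is that one handle nevertheless suffices, whatever the fibre, the base and the monodromy.

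\begin{thm}\label{main}
Let $\Sigma_h\to E\to\Sigma_g$ be a surface bundle with $h\geq2$, whose monodromy is trivial along some non-separating simple closed curve in $\Sigma_g$. Then $E$ is flat. In particular, every $\Sigma_h$-bundle over a surface is flat after one stabilisation.
\end{thm}

\noindent We do not decide whether this last stabilisation can be omitted, which is exactly the question above. The main step towards Theorem \ref{main} is to choose the lifts so that $W$ is very simple.

\begin{thm}\label{twodiscs}
Let $h\geq2$ and suppose that $[\alpha_1,\beta_1]\cdots[\alpha_k,\beta_k]=1$ in $\Gamma_h$. Then $\alpha_i,\beta_i$ are represented by diffeomorphisms $F_i,G_i$ such that $[F_1,G_1]\cdots[F_k,G_k]$ is a product of two diffeomorphisms, each of which is supported in a disc.
\end{thm}

\noindent Two observations lie behind this. First, each generator occurs twice in the surface relation, and a mapping class can be made to respect two geodesic laminations at once. Hence one can arrange that $W$ only slides points along the leaves of a given lamination. Secondly, a slide along a non-orientable lamination must have fixed points, and these cut the leaves into invariant intervals.

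Stabilisation was applied to closed leaves by Bowden \cite{Bow}. He showed that a section $S$ whose self-intersection number is divisible by $2h-2$ becomes a leaf of a flat structure after enough stabilisations. In the other direction, Milnor's inequality \cite{Mil} gives $|[S]^2|\leq g-1$ for a section that is a leaf, and this is the obstruction used in \cite{BCS} and \cite{Bay}. After one stabilisation there is no other.

\begin{thm}\label{leaves}
Let $\Sigma_h\to E\to\Sigma_g$ be a bundle with a section $S$, where $g,h\geq2$. Suppose that the monodromy $\pi_1(\Sigma_g)\to\Gamma_{h,1}$ of the pair is trivial along a non-separating simple closed curve.
\begin{enumerate}
\item The section is a leaf of a flat structure on $E$ if and only if $|[S]^2|\leq g-1$.
\item Let $E_0$ be the complement of an open tubular neighbourhood of $S$. Then every flat $S^1$-bundle that is isomorphic to $\partial E_0$ as an oriented circle bundle is the boundary of a flat structure on $E_0$.
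\end{enumerate}
\end{thm}

It was also shown in \cite{Bow} that every flat circle bundle over a surface bounds a flat disc bundle after stabilisation, and the problem of filling a given bundle was raised there. Here stabilisation can be dispensed with entirely.

\begin{thm}\label{discs}
For $g\geq2$ every homomorphism $\pi_1(\Sigma_g)\to\Diff^+(S^1)$ extends to a homomorphism $\pi_1(\Sigma_g)\to\Diff^+(D^2)$.
\end{thm}

\noindent This applies in particular to the lifts of Fuchsian actions to finite covers of the circle, and so answers a question of Mann and Tshishiku (\cite{MT}, Section 2.1).

\subsection*{Outline of paper:}
In Section \ref{lam} we prove a refined form of Theorem \ref{twodiscs}. In Section \ref{stab} we turn the resulting product into a single commutator and deduce Theorem \ref{main}. Section \ref{fill} treats concordances and fillings of flat circle bundles and is independent of the previous two. The two constructions are combined in Section \ref{closed} to prove Theorem \ref{leaves}.

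\subsection*{Notation and Conventions:}
Surfaces and bundles are oriented, homeomorphisms and embeddings of surfaces preserve orientation, and diffeomorphisms are of class $C^\infty$. We write $\Gamma_h$, $\Gamma_{h,1}$ and $\Gamma^1_h$ for the mapping class groups of the closed surface $\Sigma_h$, of $\Sigma_h$ with a marked point $p$, and of the surface $\Sigma_h^1$ with one boundary component. For $h\geq2$ a bundle is determined by its monodromy \cite{EE}. Commutators are $[f,g]=fgf^{-1}g^{-1}$, and $\Diff^c$ denotes compactly supported diffeomorphisms. The identity component of $\Diff^c$ of a surface is perfect \cite{Thu}, and $\Diff^c(\R^2)$ is connected \cite{Sma}.

If $j$ is an embedding of $\R^2$, or of an open annulus, into a surface and $t$ is a compactly supported diffeomorphism of its domain, then $jtj^{-1}$, extended by the identity, is called a \emph{copy} of $t$. Copies are \emph{disjoint} if the images of the embeddings are.

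\section{Geodesic laminations and products of commutators}\label{lam}

In this section $X$ is either $\Sigma_h$ or $\Sigma_h\setminus\{p\}$, where $h\geq2$. We fix a complete hyperbolic metric of finite area on $X$ and denote its mapping class group by $\Gamma$. By a \emph{lamination} we shall mean a compact, minimal geodesic lamination that fills $X$. Its preimage in $\HH^2$ is marked with a tilde.

We recall some standard facts (cf.\ \cite{CB}, \cite{FLP}). The group $\Gamma$ acts on laminations through its action on the circle at infinity. A lamination has no closed leaves and each half-leaf is dense in it. It meets every closed geodesic, and every other lamination, transversally. By compactness the angles of intersection are then bounded away from $0$ and $\pi$, and every sufficiently long leaf segment contains an intersection point.

The following lemma is a version of a construction that Casson and Bleiler \cite{CB} carry out for the two invariant laminations of a pseudo-Anosov class.

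\begin{lem}\label{pair}
Let $\lambda,\mu$ be laminations and let $\alpha\in\Gamma$. Then $\alpha$ is represented by a homeomorphism that maps the leaves of $\lambda$ onto those of $\alpha\lambda$, and the leaves of $\mu$ onto those of $\alpha\mu$.
\end{lem}

\begin{proof}
We may assume that $\lambda\neq\mu$. Call the points of $\tilde\lambda\cap\tilde\mu$ \emph{vertices}, the closures of their complementary intervals in the leaves \emph{edges}, and the closures of the components of $\HH^2\setminus(\tilde\lambda\cup\tilde\mu)$ \emph{cells}. Edges have bounded length and cells are convex. Apart from the cells covering a neighbourhood of the cusp, the interior of each cell embeds in $X$. Such a cell has bounded area and its exterior angles are bounded below, so by Gauss--Bonnet it is a compact polygon with a bounded number of sides.

A lift of $\alpha$ acts on the circle at infinity and preserves the cyclic order. It therefore induces an equivariant homeomorphism $v\mapsto v'$ from the vertices of $(\lambda,\mu)$ to those of $(\alpha\lambda,\alpha\mu)$. This map is monotone along leaves and matches up edges and cells.

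We use the hyperboloid model and write $[x]$ for the point on the ray through a timelike vector $x$. For a compact cell let $c$ be the sum of its vertices. For a cusp cell let $c$ be a lightlike vector representing its parabolic point, chosen equivariantly. Define $c'$ in the same way for the corresponding cell of $(\alpha\lambda,\alpha\mu)$. We extend the map over each edge $[v_1,v_2]$, and over each triangle spanned by $c$ and a side of its cell, by
\[[rc+t_1v_1+t_2v_2]\mapsto[rc'+t_1v_1'+t_2v_2'],\]
where $r=0$ on edges. This is an equivariant bijection of $\HH^2$, which takes leaves to leaves and is continuous on each cell.

To prove continuity let $x_n\to x$. The cusp cells form a locally finite family, so it is enough to treat the case where the $x_n$ lie in pairwise distinct compact cells, or in edges, or are vertices. Then $x_n=[\sum_i t_{n,i}v_{n,i}]$ has image $[\sum_i t_{n,i}v'_{n,i}]$, where the $v_{n,i}$ are the vertices of the cell, edge or vertex in question, and the weights are non-negative with sum one. After passing to a subsequence, the number of terms is constant and all weights and vertices converge. Distinct cells have disjoint interiors, so the limit vertices span a point or a segment. In the first case there is nothing more to prove. In the second case the segment contains a non-degenerate limit of edges, so it lies in a leaf. No leaf of the other lamination crosses its interior, since it would separate the $v_{n,i}$ for large $n$. Hence the segment is an edge and each limit vertex is one of its endpoints. The images of the $x_n$ thus converge to the image of $x$.

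The inverse is continuous by symmetry, and the map descends to a homeomorphism representing $\alpha$.
\end{proof}

We say that a homeomorphism $w$ of $X$ \emph{slides along} $\lambda$ if it has a lift $\tilde w$ that commutes with the deck transformations and preserves every leaf of $\tilde\lambda$, together with its orientation and its two sides.

\begin{lem}\label{slide}
Suppose that $\prod_{i=1}^k[\alpha_i,\beta_i]=1$ in $\Gamma$ and let $\lambda$ be a lamination. Then $\alpha_i,\beta_i$ are represented by homeomorphisms $f_i,g_i$ such that $w=\prod_{i=1}^k[f_i,g_i]$ slides along $\lambda$. Moreover, every terminal subword of this product maps the leaves of $\lambda$ onto the leaves of a lamination.
\end{lem}

\begin{proof}
Write the relation as $\xi_{4k}\cdots\xi_1=1$, and set $\lambda_0=\lambda$ and $\lambda_j=\xi_j\lambda_{j-1}$. Each generator occurs once as a letter $\xi_j$, and its inverse occurs once as a letter $\xi_l$. We represent it by applying Lemma \ref{pair} to $\lambda_{j-1}$ and $\lambda_l$. Then for every $j$ the $j$-th letter of $w$ from the right maps $\lambda_{j-1}$ onto $\lambda_j$, and $\lambda_{4k}=\lambda$. Since $w$ represents the trivial class, it has a lift that commutes with the deck transformations. This lift moves the points of $\tilde\lambda$ a bounded distance and maps leaves to leaves. So it preserves each oriented leaf, and hence also its sides.
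\end{proof}

\begin{lem}\label{fixed}
Suppose that $w$ slides along a non-orientable lamination $\lambda$. Then there are bounded, convex open sets $Q'\subset Q\subset\HH^2$ and a geodesic arc $\tau\subset Q'$, whose interior crosses $\tilde\lambda$, with the following properties:
\begin{enumerate}
\item $Q$ projects injectively to $X$, and $\tilde w(Q')\subset Q$;
\item every leaf that meets $\tau$ contains a fixed point of $\tilde w$ in $Q'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\hat\lambda$ be the space of unit vectors tangent to $\lambda$. The signed distance by which $\tilde w$ moves points along leaves defines a continuous function $d$ on $\hat\lambda$, with $d(-\xi)=-d(\xi)$. Orient a leaf $\ell$ and let $C\subset\hat\lambda$ be the closure of its set of positive tangent vectors. Then $C$ projects onto $\lambda$. If $C\cap(-C)$ were empty, then $C$ would be an orientation of $\lambda$. So $C\cap(-C)$ is the preimage of a non-empty closed union of leaves, and $C=\hat\lambda$ by minimality. It follows that either $d$ vanishes identically, or it takes both signs along $\ell$.

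In the first case let $J$ be any segment of a lift $\tilde\ell$. In the second case let $J\subset\tilde\ell$ be a segment at whose endpoints $d$ has opposite signs. Let $Q$ be a thin metric neighbourhood of a segment of $\tilde\ell$ containing $J\cup\tilde w(J)$. It projects injectively because $\ell$ is simple and not closed. Let $Q'$ be a thinner neighbourhood of $J$ with $\tilde w(Q')\subset Q$. If $\tau$ is a sufficiently short arc crossing $J$, then (2) holds, trivially in the first case and by the intermediate value theorem in the second.
\end{proof}

We next isolate the finite part of this picture, which survives approximation by diffeomorphisms.

\begin{defn}
A skeleton in $X$ consists of the following data:
\begin{enumerate}
\item a non-empty finite union $O$ of disjoint smooth closed discs;
\item finitely many disjoint smooth arcs $e$, meeting $O$ exactly in their endpoints, such that each component of $X\setminus(O\cup\bigcup e)$ is an open disc or a once-punctured open disc;
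\item pairwise disjoint open discs $U_e\subset X\setminus O$, where $U_e$ contains the interior of $e$.
\end{enumerate}
The components in (2) are called faces. A homeomorphism is adapted to the skeleton if it is the identity near $O$ and maps the interior of each arc $e$ into $U_e$.
\end{defn}

\begin{lem}\label{frag}
An adapted diffeomorphism $W$ is a product $W'W''$, where $W'$ has compact support in $\bigcup U_e$ and $W''$ is supported in the union of the faces.
\end{lem}

\begin{proof}
In the plane $U_e$, the interior of $e$ and its image under $W$ are properly embedded lines, whose parametrisations agree outside a compact set. By the smooth Schoenflies theorem and the uniqueness of tubular neighbourhoods, some element of $\Diff^c(U_e)$ agrees with $W$ near the interior of $e$. Let $W'$ be the product of these elements. Then $W''=W'^{-1}W$ is the identity near $O\cup\bigcup e$.
\end{proof}

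We shall modify products of commutators as follows. Write $w=v[f,g]$, where $[f,g]=[f_k,g_k]$ is the last commutator, and set $P=gv^{-1}$. Let $u$ be supported in a finite union of disjoint discs in $X$. Replacing $f$ by $v^{-1}uvf$ changes neither its mapping class nor $P$, and it replaces $w$ by
\begin{equation}\label{move}
u\,w\,(Pu^{-1}P^{-1}).
\end{equation}

Call a mapping class \emph{effective} if it acts non-trivially on the space of projective measured laminations. The only classes that are not effective are the identity and the hyperelliptic involution of the closed surface of genus two (cf.\ \cite{FM}, Section 3.4).

\begin{prop}\label{top}
Suppose that $\prod_{i=1}^k[\alpha_i,\beta_i]=1$ in $\Gamma$ and that $\beta_k$ is effective. Then there are representing homeomorphisms and a skeleton such that $w$ is adapted and $P(O)\cap O=\emptyset$.
\end{prop}

\begin{proof}
\emph{Step 1: the lamination.} There is a pseudo-Anosov class with an odd-pronged singularity \cite{MS}. Its stable lamination is non-orientable and uniquely ergodic, and its orbit is dense among projective measured laminations \cite{FLP}. So the effective class $\alpha_k\beta_k\alpha_k^{-1}$ moves some lamination in this orbit, which we write as $\beta_k^{-1}\lambda$. Thus $\lambda$ is non-orientable and
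\[[\alpha_k,\beta_k]\lambda\neq\beta_k^{-1}\lambda.\]
Choose representatives as in Lemma \ref{slide}. If $I$ is a compact leaf segment of $\lambda$, then $v^{-1}(I)=[f,g]w^{-1}(I)$ and $g^{-1}(I)$ are leaf segments of these two distinct laminations. Hence
\begin{equation}\label{finite}
I\cap P^{-1}(I)=v\bigl(v^{-1}(I)\cap g^{-1}(I)\bigr)\ \text{ is finite.}
\end{equation}
Choose $Q$, $Q'$ and $\tau$ as in Lemma \ref{fixed}, and identify them with their images in $X$.

\emph{Step 2: a long leaf segment.} Fix a leaf $\ell$ of $\lambda$. It returns to $\tau$ infinitely often, and each segment of $\ell$ with endpoints on $\tau$ can be closed up along $\tau$ to form a loop. There are arbitrarily long segments of this kind whose initial and final tangent vectors are arbitrarily close. The closed geodesic homotopic to such a loop follows the segment closely. Therefore every simple closed geodesic of $X$ has non-zero geometric intersection number with one of our loops. An increasing sequence of essential subsurfaces stabilises up to isotopy, so finitely many of the loops already fill $X$.

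Let $I\subset\ell$ be a compact segment that contains the corresponding finitely many segments and whose endpoints lie outside $Q$. Then $I\cap Q$ is a finite union of disjoint chords of $Q$. As $\tilde w$ preserves the leaves and their sides,
\begin{equation}\label{strips}
w(C\cap Q')\subset C\quad\text{for each component $C$ of $Q\setminus I$.}
\end{equation}
Let $I_1,\dots,I_n$ be the chords that meet $\tau$, in their order along $\tau$, and choose fixed points $y_i\in I_i\cap Q'$ of $\tilde w$. Let $L\subset Q'$ be a compact convex neighbourhood of these points.

\emph{Step 3: fixed discs.} Choose $x_i\in I_i\setminus\{y_i\}$ close to $y_i$. The points $x_i$ and $w(x_i)$ lie on the same side of $y_i$ in $I_i$. So by \eqref{finite} we may assume that the segment between them misses $P^{-1}(I)$. Choose disjoint, thin, convex open neighbourhoods $\Omega_i\subset L$ of these segments, each meeting $I$ in a single interval, such that $P(\overline{\Omega}_i)\cap I=\emptyset$. By taking $x_i$ close enough to $y_i$, we also arrange that the diameter of $P(\Omega_i)$ is less than the distance from $L$ to $X\setminus Q'$.

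There is a homeomorphism $u$ supported in $\bigcup\Omega_i$ that preserves $I$ and its sides and satisfies $uw=\mathrm{Id}$ near each $x_i$. Indeed, one extends the germ of $w^{-1}$ at $w(x_i)$ first over $I\cap\Omega_i$, and then over the two halves of $\Omega_i$ by the Schoenflies theorem. Apply \eqref{move} and denote the new product by
\[w_1=uw(Pu^{-1}P^{-1}).\]
The last factor is the identity near $I$. Hence $w_1$ is the identity near each $x_i$, and it preserves every segment of $I$ that is bounded by two of these points.

\emph{Step 4: the skeleton.} Let $\sigma_i\subset L$ be the geodesic segment from $x_i$ to $x_{i+1}$. A chord of $I\cap Q$ crossing its interior would separate $I_i$ from $I_{i+1}$, and so would meet $\tau$ between them. Thus the interior of $\sigma_i$ lies in a component $C_i$ of $Q\setminus I$, and these components are distinct. If $P(\Omega_j)$ meets $\sigma_i$, then it is contained in $C_i\cap Q'$. By \eqref{strips}, and since $u$ preserves $C_i$, it follows that $w_1$ maps the interior of $\sigma_i$ into $C_i$.

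Let $G$ be the graph formed by the $\sigma_i$ and the smallest segment of $I$ containing all the $x_i$. It is connected, and the filling loops of Step 2 can be homotoped into it, because $Q$ is simply connected. So each boundary curve of a regular neighbourhood of $G$ bounds a disc or a once-punctured disc in $X\setminus G$.

The set $C_i$ is convex and $w_1$ is the identity near the ends of $\sigma_i$. Hence the interiors of $\sigma_i$ and $w_1(\sigma_i)$ lie in an open convex polygon whose closure is contained in $C_i\cup\{x_i,x_{i+1}\}$. The remaining open edges of $G$ are invariant under $w_1$. They have thin disc neighbourhoods, tapering at the vertices, that are disjoint from each other and from these polygons. Let $O$ consist of small round discs about the $x_i$, and remove $O$ from the edges, the polygons and the thin neighbourhoods. This gives a skeleton to which $w_1$ is adapted. Finally $P(x_i)\notin I$, so that $P(O)\cap O=\emptyset$ if the discs are small enough.
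\end{proof}

To pass to diffeomorphisms we use two classical facts. A homeomorphism of a closed surface that is a local diffeomorphism near a closed set is a uniform limit of diffeomorphisms that agree with it near that set (cf.\ \cite{Mun}). If a closed disc $D_1$ lies in the interior of a closed disc $D_2$, then an embedding of $D_2$ that is uniformly close to the inclusion agrees near $D_1$ with a homeomorphism that is close to the identity and supported in the interior of $D_2$ \cite{EK}. By the first fact, this homeomorphism can be taken to be a diffeomorphism if the embedding is smooth.

\begin{prop}\label{smooth}
Suppose that $\prod_{i=1}^k[\alpha_i,\beta_i]=1$ in $\Gamma$, that $\beta_k$ is effective, and let $\zeta\in\Diff^c(\R^2)$. Then there are representatives $F_i,G_i\in\Diff^c(X)$ and a skeleton such that
\[\prod_{i=1}^k[F_i,G_i]=ZW,\]
where $W$ is adapted and $Z$ is a copy of $\zeta$ inside $O$.
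\end{prop}

\begin{proof}
We start from Proposition \ref{top}. Enlarge the discs of $O$ twice, to obtain $O\subset O_1\subset O_2$ with $w=\mathrm{Id}$ on $O_2$ and $P(O_2)\cap O_2=\emptyset$. Any homeomorphism that is the identity on $O_1$ and is sufficiently close to $w$ is adapted.

Regard $f_i,g_i$ as homeomorphisms of $\Sigma_h$ and approximate them uniformly by diffeomorphisms, which we take to be the identity near $p$ in the punctured case. Close approximations represent the same classes, and the new map $P$ still moves $O_2$ off itself. The new product of commutators $W_0$ is close to the identity on $O_2$. So there is a diffeomorphism $u$, supported in $O_2$ and close to the identity, with $uW_0=\mathrm{Id}$ on $O_1$. After applying \eqref{move}, the product becomes a diffeomorphism $W_1$ that is the identity on $O_1$ and is as close to $w$ as we wish.

Now apply \eqref{move} again, with $u=Z$ a copy of $\zeta$ in a very small disc in $O$. The product becomes $ZW$ with $W=W_1PZ^{-1}P^{-1}$. This diffeomorphism is again the identity on $O_1$ and close to $w$, so it is adapted.
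\end{proof}

\begin{proof}[Proof of Theorem \ref{twodiscs}]
If no generator is effective, then all of them are represented by the identity or by one fixed hyperelliptic involution, and the product of commutators is trivial. Otherwise we regard the generators as standard generators for a surface with one boundary component. Diffeomorphisms fixing the boundary act transitively on non-separating simple closed curves, so after a change of generators that preserves the product of commutators, $\beta_k$ is effective. Apply Proposition \ref{smooth} with $\zeta=\mathrm{Id}$ and then Lemma \ref{frag}. Each of $W'$ and $W''$ is supported in finitely many disjoint closed discs, and these can be joined by bands to form a single disc.
\end{proof}

\section{Flat structures after one stabilisation}\label{stab}

The purpose of the factor $Z$ in Proposition \ref{smooth} is to make $ZW$ a single commutator. Since $\zeta$ has to be chosen before $W$ is known, we need the uniform simplicity of $\Diff^c(\R^2)$. Fix a non-trivial element $s\in\Diff^c(\R^2)$, and set $s_i=s$ for even $i$ and $s_i=s^{-1}$ for odd $i$. The following lemma is known (cf.\ \cite{BIP}), and we recall the argument in order to fix the signs.

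\begin{lem}\label{eight}
Every element of $\Diff^c(\R^2)$ can be written as $(c_8s_8c_8^{-1})\cdots(c_1s_1c_1^{-1})$ with $c_i\in\Diff^c(\R^2)$.
\end{lem}

\begin{proof}
Every element of this group is a product of two commutators (\cite{BIP}, \cite{Tsu}). Given $x,y\in\Diff^c(\R^2)$, some conjugate $r$ of $s$ displaces a disc containing both supports. Then $rx^{-1}r^{-1}$ commutes with $x$ and $y$, so that
\[[x,y]=[[x,r],y]=(xrx^{-1})\,r^{-1}\,(yry^{-1})\,(yxr^{-1}x^{-1}y^{-1}).\qedhere\]
\end{proof}

From now on $\zeta$ is a product of disjoint copies of $s_1,\dots,s_8$.

\begin{lem}\label{telescope}
Let $Z$ be a copy of $\zeta$ inside $O$. Let $W'$ and $W''$ each have compact support in an open disc in $X\setminus O$, where these two discs may intersect. Then there are elements $t_0,\dots,t_8\in\Diff^c(\R^2)$ and a diffeomorphism $K$ supported in $O$, such that both $W''^{-1}K$ and $W'ZK$ are products of disjoint copies of $t_0,\dots,t_8$.
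\end{lem}

\begin{proof}
Choose $t_0$ and $t_8$ so that $W'$ is a copy of $t_0$ and $W''^{-1}$ is a copy of $t_8$. Applying Lemma \ref{eight} to $t_8t_0^{-1}$ we obtain elements with
\[t_i=c_is_ic_i^{-1}t_{i-1}\quad\text{for }1\leq i\leq8.\]
In the chart in which $Z$ is given by $s_i$, define $K$ to be $c_i^{-1}t_{i-1}c_i$. Then $ZK$ is given there by $c_i^{-1}t_ic_i$. Thus $K$ consists of copies of $t_0,\dots,t_7$, and $ZK$ consists of copies of $t_1,\dots,t_8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose standard generators $a_i,b_i$ of $\pi_1(\Sigma_g)$ so that $a_g$ is the given curve, and denote their monodromies by $\alpha_i,\beta_i$. Then
\[\alpha_g=1\quad\text{and}\quad\prod_{i<g}[\alpha_i,\beta_i]=1.\]
If none of the classes $\alpha_i,\beta_i$ with $i<g$ is effective, then they have commuting representatives. In that case we represent $\alpha_g$ by the identity and $\beta_g$ by any diffeomorphism. This includes the case $g=1$.

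Otherwise we may assume as before that $\beta_{g-1}$ is effective. Proposition \ref{smooth} and Lemma \ref{frag} give representatives with
\[V=\prod_{i<g}[F_i,G_i]=ZW'W'',\]
where $W'$ and $W''$ are each supported in a disc in $\Sigma_h\setminus O$. Let $K$ be as in Lemma \ref{telescope} and set $A=W''^{-1}K$. Then $A$ is isotopic to the identity, and $A$ and $VA=W'ZK$ are products of disjoint copies of the same nine elements.

Any two ordered systems of nine disjoint, parametrised closed discs in $\Sigma_h$ are ambient isotopic. So every mapping class contains a diffeomorphism carrying one such system to the other. In particular, $\beta_g$ has a representative $B$ with $BAB^{-1}=VA$. Hence
\[V[A,B]=(VA)(BAB^{-1})^{-1}=\mathrm{Id},\]
and $F_i,G_i,A,B$ define a lift of the monodromy. The second statement follows because the monodromy of a stabilisation is trivial along the curves in the new handle.
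\end{proof}

Theorem \ref{main} also applies to bundles that are not presented as stabilisations.

\begin{cor}
For every $\Sigma_h$-bundle $E$ over a surface with $h\geq2$, the fibre sum of $E$ with itself along the identity of a fibre is flat.
\end{cor}

\begin{proof}
We may assume that the base has positive genus. The fibre sum is the pullback of $E$ to the branched double cover obtained by slitting two copies of the base along an arc and gluing them crosswise. Join the two branch points by a second arc, which forms a non-separating simple closed curve together with the slit. The preimage of this arc is a simple closed curve with trivial monodromy. It is non-separating, since some closed curve in the base crosses the slit once and misses the second arc.
\end{proof}

Bryan and Donagi \cite{BD} constructed surface bundles with non-zero signature over $\Sigma_2$. Stabilisation does not change the signature, so we also obtain the following.

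\begin{cor}
There are flat surface bundles with non-zero signature over $\Sigma_g$ for every $g\geq3$.
\end{cor}

\section{Concordances and fillings of flat $S^1$-bundles}\label{fill}

In this section $g\geq2$, and we write $\pi=\pi_1(\Sigma_g)$, $a=a_g$ and $b=b_g$. We shall let $a$ act on an annulus by a translation, so that the failure of the surface relation is recorded by a diffeomorphism of the quotient torus. This is the rolling-up idea of Mather \cite{Mat}. The first handle is then used to remove this diffeomorphism, one commutator at a time.

Let $Y=S^1\times\R$, with coordinates $(x,t)$. By an \emph{action} we mean an action of $\pi$ on $Y$ by diffeomorphisms that change $t$ by a bounded amount. Lift the generators to $\R^2$. The product of their commutators is then a power $z^e$ of the generating deck transformation, and $e$ is the \emph{Euler number} of the action. It can be read off near either end of $Y$.

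Fix a translation $R(x,t)=(x,t+\kappa)$ with $\kappa>0$. For actions $\chi,\chi'$ that commute with $R$, we write $\chi\prec\chi'$ if there is an action whose generators agree with those of $\chi$ near $-\infty$ and with those of $\chi'$ near $+\infty$. This relation preserves Euler numbers. It is also transitive: after the second of two interpolating actions is conjugated by a high power of $R$, the two agree on an arbitrarily long annulus and can be spliced there.

For a diffeomorphism $\Theta$ that commutes with $R$, let $\chi_\Theta$ be the action with $a\mapsto R$ and $b\mapsto\Theta$, in which all other generators act trivially. If the support of $u\in\Diff^c(Y)$ is disjoint from its translates under the non-zero powers of $R$, then we set
\[\hat u=\prod_{n\in\Z}R^nuR^{-n},\qquad u_+=\prod_{n\geq0}R^nuR^{-n}.\]
Then $\hat u$ commutes with $R$, and
\begin{equation}\label{roll}
u_+Ru_+^{-1}=uR.
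\end{equation}

\begin{lem}\label{abelian}
If $\chi_\Theta$ and $\chi_{\Theta'}$ have the same Euler number, then $\chi_\Theta\prec\chi_{\Theta'}$.
\end{lem}

\begin{proof}
By assumption the lifts of $\Theta'\Theta^{-1}$ and $R$ to $\R^2$ commute. So the diffeomorphism that $\Theta'\Theta^{-1}$ induces on the torus $Y/\langle R\rangle$ acts trivially on the fundamental group, and is isotopic to the identity. Since $R$ is joined to the identity by translations, $\Theta'\Theta^{-1}$ is isotopic to the identity through diffeomorphisms commuting with $R$. Fragmenting this isotopy on the torus expresses $\Theta'\Theta^{-1}$ as a product of maps $\hat u$, where each $u$ is supported in a disc that embeds in the torus. As $\Diff^c(\R^2)$ is perfect, we may assume that $u=[c,d]$ with $c,d$ supported in the same disc.

By transitivity it suffices to treat the case $\Theta'=\hat u\Theta$. We set
\[a_1\mapsto c,\quad b_1\mapsto d,\quad a\mapsto R,\quad b\mapsto u_+\Theta,\]
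and let the remaining generators act trivially. The surface relation holds by \eqref{roll}, and this action has the required form near both ends.
\end{proof}

If an action $\chi$ commutes with all translations in the $t$-direction, then multiplying $\chi(a)$ by $R$ gives an action $\chi^R$ with the same Euler number.

\begin{lem}\label{ends}
Let $\chi$ commute with all translations in the $t$-direction. For every sufficiently large $\kappa$ there are $\Theta,\Theta'$ with $\chi_\Theta\prec\chi^R\prec\chi_{\Theta'}$.
\end{lem}

\begin{proof}
Each generator acts by a map of the form $(x,t)\mapsto(\phi(x),t+\psi(x))$. Using an isotopy of $\phi$ and a slow cut-off of $\psi$, we obtain a diffeomorphism that agrees with this map near $+\infty$ and with the identity near $-\infty$. We do this for all generators except $b$. Let $V$ be the resulting product of the first $g-1$ commutators, let $A_0$ be the map obtained from $a$, and set $A=RA_0$.

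For large $\kappa$ both $A$ and $VA$ increase $t$ by at least $1$. Both agree with $R$ near $-\infty$, and $VA=\chi(b)A\chi(b)^{-1}$ near $+\infty$. Hence the sequence
\[(VA)^{-n}\chi(b)A^n\]
is eventually constant on compact sets, as is the sequence of inverses. Its limit $B$ is a diffeomorphism that agrees with $\chi(b)$ near $+\infty$ and satisfies $BAB^{-1}=VA$. Near $-\infty$ it commutes with $R$, so it agrees there with $\Theta=\lim R^nBR^{-n}$, which commutes with $R$ everywhere. Since $V[A,B]=\mathrm{Id}$, we have $\chi_\Theta\prec\chi^R$. The second relation follows in the same way, with the roles of the two ends exchanged and $n\to-\infty$.
\end{proof}

\begin{prop}\label{concordance}
Let $\sigma_0,\sigma_1\colon\pi\to\Diff^+(S^1)$ have the same Euler number $e$.
\begin{enumerate}
\item There is a smooth action of $\pi$ on a compact annulus, which is given by $\sigma_0\times\mathrm{Id}$ and $\sigma_1\times\mathrm{Id}$ near the two boundary components.
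\item If $|e|\leq g-1$, then there is a smooth action of $\pi$ on $D^2$ that fixes the origin and is given by $\sigma_1\times\mathrm{Id}$ near the boundary.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi_i=\sigma_i\times\mathrm{Id}$. Lemmas \ref{abelian} and \ref{ends} give $\chi_0^R\prec\chi_1^R$ for large $\kappa$. Choose a smooth vector field on $[-1,2]$ that is positive on $(0,1)$ and vanishes elsewhere. Its flow identifies $\R$ with $(0,1)$, in such a way that translations extend smoothly by the identity. The interpolating action on $S^1\times(0,1)$ therefore extends smoothly to $S^1\times[-1,2]$ by $\sigma_0\times\mathrm{Id}$ and $\sigma_1\times\mathrm{Id}$. This proves (1).

If $|e|\leq g-1$, then there is a representation $\pi\to GL^+(2,\R)$ with Euler number $e$ \cite{Mil}. Identify $\R^2\setminus\{0\}$ with $Y$ by taking $t$ to be the logarithm of the radius, and now let $\chi_0$ be this linear action. Translations correspond to homotheties, so $\chi_0$ commutes with them and $\chi_0^R$ is again linear. As before $\chi_0^R\prec\chi_1^R$. The interpolating action extends smoothly over the origin, and we extend it at the other end as in (1).
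\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}]
Let $\sigma$ be the given homomorphism and $\chi=\sigma\times\mathrm{Id}$. Choose $\kappa$ as in Lemma \ref{ends}, and identify $Y$ with $\R^2\setminus\{0\}$ as above. Let $\Delta$ be an $m$-fold Dehn twist supported in the annulus $\{0<t<\kappa\}$. Choose $c\in\Diff^c(\R^2)$ so that $c\Delta c^{-1}$ is supported in a small disc inside this annulus, and set $u=[\Delta,c]$. By \eqref{roll} the assignment
\[a_1\mapsto\Delta,\quad b_1\mapsto c,\quad a\mapsto R,\quad b\mapsto u_+,\]
with the other generators acting trivially, is a smooth action of $\pi$ on $\R^2$. Near infinity it agrees with $\chi_{\hat u}$.

On the annulus, $u$ is isotopic to $\Delta$ with compact support. So $\chi_{\hat u}$ has Euler number $\pm m$, and we choose $m$ so that this is the Euler number of $\sigma$. Then $\chi_{\hat u}\prec\chi^R$ by Lemmas \ref{abelian} and \ref{ends}. Splicing gives an action on $\R^2$ that agrees with $\chi^R$ near infinity. This extends to a closed disc as in Proposition \ref{concordance}.
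\end{proof}

\section{Closed leaves and fillings of higher genus}\label{closed}

We now let $X=\Sigma_h\setminus\{p\}$. The kernel of $\Gamma_h^1\to\Gamma_{h,1}$ is generated by the Dehn twist about the boundary. The Euler class of this central extension evaluates on the monodromy of a bundle with section $S$ to give $\pm[S]^2$. It is also the Euler class of the action of $\Gamma_{h,1}$ on the circle at infinity of $\Sigma_h$ \cite{Mor2}. So by Wood's inequality \cite{Woo}, its value on a surface of genus $k\geq1$ is at most $2k-2$ in absolute value. Every integer in this range is the Euler number of a representation $\pi_1(\Sigma_k)\to PSL(2,\R)$ (cf.\ \cite{Gol}).

\begin{prop}\label{collar}
Let $g,h\geq2$ and let $\rho\colon\pi_1(\Sigma_g)\to\Gamma_{h,1}$ be trivial on a non-separating simple closed curve. Then $\rho$ lifts to a smooth action on $X$ that has the form $\sigma_0\times\mathrm{Id}$ in polar coordinates near $p$, for some $\sigma_0\colon\pi_1(\Sigma_g)\to\Diff^+(S^1)$.
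\end{prop}

\begin{proof}
We use the notation of the proof of Theorem \ref{main}. If $\alpha_i=\beta_i=1$ for all $i<g$, then it suffices to represent $\beta_g$ by an element of $\Diff^c(X)$. Otherwise we may assume that $\beta_{g-1}$ is effective. Proposition \ref{smooth} and Lemma \ref{frag} then give $F_i,G_i\in\Diff^c(X)$ with
\[\prod_{i<g}[F_i,G_i]=ZW'W''T,\]
where $W''$ is supported in the unpunctured faces and $T$ has compact support in the punctured face. On this open annulus $T$ is isotopic to an $m$-fold Dehn twist. The other three factors are trivial in $\Gamma^1_h$, so $|m|\leq2(g-1)-2$.

Let $N$ be a small punctured disc about $p$, contained in the punctured face, on which all of these diffeomorphisms are the identity. Let $N'\subset N$ be a smaller one. Choose $\sigma_0\colon\pi_1(\Sigma_{g-1})\to PSL(2,\R)$ with Euler number $\pm m$. Inside $N'$ we alter each $F_i$ and $G_i$ by a diffeomorphism that preserves the radius and interpolates between the identity and $\sigma_0\times\mathrm{Id}$ near $p$. This does not change their classes in $\Gamma_{h,1}$. The product of commutators acquires a factor $T'$ with compact support in $N'$, whose twisting number is the Euler number of $\sigma_0$ up to a universal sign. We choose the sign above so that this twisting number is $-m$.

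We parametrise all annuli around $p$ by $Y$, with $t$ increasing towards $p$. Then $T^{-1}$ and $T'$ are copies of two elements in the same component of $\Diff^c(Y)$. The identity component is perfect, so there are elements of $\Diff^c(Y)$ with
\[r_{j-1}=[c_j,d_j]\,r_j\quad\text{for }1\leq j\leq n,\]
such that $T^{-1}$ is a copy of $r_0$ and $T'$ is a copy of $r_n$. Choose disjoint concentric annuli $Y_1,\dots,Y_n$ in $N\setminus N'$, numbered towards $p$, and write $r^{(j)}$ for the copy of an element $r$ in $Y_j$. Multiply $F_1$ by $\prod_j c_j^{(j)}$ and $G_1$ by $\prod_j d_j^{(j)}$. The mapping classes are again unchanged, and the product of commutators becomes
\[V=ZW'W''T\cdot\prod_{j=1}^n[c_j,d_j]^{(j)}\cdot T'.\]

We enclose the support of $W'$ in a disc that misses $O$ and $\overline N$. We enclose the support of $W''$ in a disc that misses $O$ and a closed punctured disc containing $N$ and the support of $T$. Let $K$ be given by Lemma \ref{telescope}, and set
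\[A=(W''^{-1}K)\cdot T^{-1}\prod_{j=1}^nr_j^{(j)},\qquad\text{so that}\qquad VA=(W'ZK)\cdot\Bigl(\prod_{j=1}^nr_{j-1}^{(j)}\Bigr)T'.\]
Each of these maps consists of disjoint copies of $r_0,\dots,r_n$ in nested annuli around $p$, in this order, together with disjoint copies of $t_0,\dots,t_8$ in discs outside the outermost annulus. Any two such systems of parametrised compact annuli and discs are related by a compactly supported isotopy of $X$. Hence $\beta_g$ has a representative $B\in\Diff^c(X)$ with $BAB^{-1}=VA$, and so $V[A,B]=\mathrm{Id}$. Since $A$ and $B$ are the identity near $p$, the resulting action has the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leaves}]
Remove a small invariant punctured disc from the action of Proposition \ref{collar}. This gives a flat structure on $E_0$ whose holonomy is $\sigma_0\times\mathrm{Id}$ near the boundary. The circle bundle defined by $\sigma_0$ is thus $\partial E_0$, the unit normal bundle of $S$.

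Attaching the annulus of Proposition \ref{concordance}(1) to the fibre replaces $\sigma_0$ by any circle action with the same Euler number, and it does not change the monodromy in $\Gamma_{h,1}$. This proves (2).

If $|[S]^2|\leq g-1$, then we attach the disc of Proposition \ref{concordance}(2) instead. We obtain a lift of the monodromy to diffeomorphisms of $\Sigma_h$ fixing $p$, so $S$ is a leaf. Conversely, if $S$ is a leaf, then the linear holonomy makes its normal bundle flat, and the inequality is Milnor's \cite{Mil}.
\end{proof}

When a bundle with a section is stabilised, we extend the section by a constant one. This leaves its self-intersection number unchanged.

\begin{cor}
Let $g\geq1$ and $h\geq2$. Every section $S$ of a $\Sigma_h$-bundle over $\Sigma_g$ becomes a leaf of a flat structure after
\[\max\bigl\{1,\ |[S]^2|+1-g\bigr\}\]
stabilisations. If $|[S]^2|\geq g$, then no smaller number suffices.
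\end{cor}

\noindent For example, for $g\geq2$ the diagonal of $\Sigma_g\times\Sigma_g$, which is not a leaf of any flat structure \cite{BCS}, needs exactly $g-1$ stabilisations.

Finally, Mann and Tshishiku (\cite{MT}, Section 2.1) ask for the least genus to which a flat circle bundle must be stabilised in order to bound a flat $\Sigma_h^1$-bundle. Theorem \ref{leaves} reduces this to a question about mapping class groups, up to an error of one handle.

\begin{cor}
Let $M$ be a flat $S^1$-bundle over $\Sigma_g$ and let $g,h\geq2$. Let $g_0$ be the least genus of a surface over which some $\Sigma_h^1$-bundle, not necessarily flat, has boundary with the Euler number of $M$. If $g'\geq g$, then the stabilisation of $M$ over $\Sigma_{g'}$ bounds a flat $\Sigma_h^1$-bundle whenever $g'>g_0$, and it bounds no $\Sigma_h^1$-bundle when $g'<g_0$.
\end{cor}

\begin{proof}
The second claim is the definition of $g_0$. For the first, cap off the fibres of the bundle over $\Sigma_{g_0}$ by discs, stabilise the resulting bundle and section $g'-g_0$ times, and apply Theorem \ref{leaves}(2).
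\end{proof}

\begin{thebibliography}{BHW}

\bibitem[Bay]{Bay} R.\ \.I.\ Baykur, \emph{Flat bundles and commutator lengths}, Michigan Math.\ J.\ \textbf{63} (2014), 333--344.

\bibitem[BCS]{BCS} M.\ Bestvina, T.\ Church and J.\ Souto, \emph{Some groups of mapping classes not realized by diffeomorphisms}, Comment.\ Math.\ Helv.\ \textbf{88} (2013), 205--220.

\bibitem[Bow]{Bow} J.\ Bowden, \emph{Flat structures on surface bundles}, Algebr.\ Geom.\ Topol.\ \textbf{11} (2011), 2207--2235.

\bibitem[BHW]{BHW} J.\ Bowden, S.\ Hensel and R.\ Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J.\ Amer.\ Math.\ Soc.\ \textbf{35} (2022), 211--231.

\bibitem[BD]{BD} J.\ Bryan and R.\ Donagi, \emph{Surface bundles over surfaces of small genus}, Geom.\ Topol.\ \textbf{6} (2002), 59--67.

\bibitem[BIP]{BIP} D.\ Burago, S.\ Ivanov and L.\ Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, in: Groups of diffeomorphisms, Adv.\ Stud.\ Pure Math.\ \textbf{52} (2008), 221--250.

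\bibitem[CB]{CB} A.\ Casson and S.\ Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem[EE]{EE} C.\ Earle and J.\ Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J.\ Differential Geom.\ \textbf{3} (1969), 19--43.

\bibitem[EK]{EK} R.\ Edwards and R.\ Kirby, \emph{Deformations of spaces of imbeddings}, Ann.\ of Math.\ \textbf{93} (1971), 63--88.

\bibitem[FM]{FM} B.\ Farb and D.\ Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FLP]{FLP} A.\ Fathi, F.\ Laudenbach and V.\ Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem[Gol]{Gol} W.\ Goldman, \emph{Topological components of spaces of representations}, Invent.\ Math.\ \textbf{93} (1988), 557--607.

\bibitem[KM]{KM} D.\ Kotschick and S.\ Morita, \emph{Signatures of foliated surface bundles and the symplectomorphism groups of surfaces}, Topology \textbf{44} (2005), 131--149.

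\bibitem[MT]{MT} K.\ Mann and B.\ Tshishiku, \emph{Realization problems for diffeomorphism groups}, in: Breadth in contemporary topology, Proc.\ Sympos.\ Pure Math.\ \textbf{102} (2019); arXiv:1802.00490.

\bibitem[MS]{MS} H.\ Masur and J.\ Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment.\ Math.\ Helv.\ \textbf{68} (1993), 289--307.

\bibitem[Mat]{Mat} J.\ Mather, \emph{Commutators of diffeomorphisms}, Comment.\ Math.\ Helv.\ \textbf{49} (1974), 512--528.

\bibitem[Mil]{Mil} J.\ Milnor, \emph{On the existence of a connection with curvature zero}, Comment.\ Math.\ Helv.\ \textbf{32} (1958), 215--223.

\bibitem[Mor1]{Mor1} S.\ Morita, \emph{Characteristic classes of surface bundles}, Invent.\ Math.\ \textbf{90} (1987), 551--577.

\bibitem[Mor2]{Mor2} S.\ Morita, \emph{Characteristic classes of surface bundles and bounded cohomology}, in: A f\^ete of topology, Academic Press, 1988, 233--257.

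\bibitem[Mun]{Mun} J.\ Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann.\ of Math.\ \textbf{72} (1960), 521--554.

\bibitem[Sma]{Sma} S.\ Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{10} (1959), 621--626.

\bibitem[Thu]{Thu} W.\ Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull.\ Amer.\ Math.\ Soc.\ \textbf{80} (1974), 304--307.

\bibitem[Tsu]{Tsu} T.\ Tsuboi, \emph{On the uniform perfectness of diffeomorphism groups}, in: Groups of diffeomorphisms, Adv.\ Stud.\ Pure Math.\ \textbf{52} (2008), 505--524.

\bibitem[Woo]{Woo} J.\ Wood, \emph{Bundles with totally disconnected structure group}, Comment.\ Math.\ Helv.\ \textbf{46} (1971), 257--273.

\end{thebibliography}

\end{document}
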